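# Higher-order matching is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that higher-order matching modulo βη is undecidable in the simply typed λ-calculus with one base type and no constants. It is undecidable already for a fixed left-hand side with one unknown of order 7. This refutes Huet's conjecture and contradicts the decidability theorem published by Stirling in 2009. As consequences, factorisation of morphisms in the free cartesian closed category is undecidable, and there is a terminating higher-order rewrite system with one rule whose one-step relation is undecidable.

## 1. Introduction

Simple types are built from a base type $o$ by $\to$. The order of $o$ is 1. The order of $A_1\to\dots\to A_r\to o$ is one more than the largest order of an $A_i$. Equality of terms always means βη-equality.

*Higher-order matching* is the following problem: given terms $M$ and $N$ of the same type, with $N$ closed, is some substitution instance of $M$ equal to $N$? Huet [7] conjectured that it is decidable. It is Problem 94 of the RTA list [16].

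Matching is the first decision problem of higher-order rewriting, since it asks whether a rule applies to a term. Hirschowitz [6] gives a semantics in cartesian closed 2-categories for rewrite rules with arbitrary left-hand sides, and leaves the decidability questions of that setting open [6, §4.1].

### Previous results

- Matching is decidable when the unknowns have order at most 2 (Huet [7]), 3 (Dowek [1]) or 4 (Padovani [12]). Padovani [11] also proved decidability, at all orders, of interpolation problems whose right-hand sides are constants of base type.
- Statman [13] reduced matching to λ-definability in finite models. Loader [9] proved the latter undecidable, which does not settle matching.
- Matching modulo β alone is undecidable (Loader [10]; see also Joly [8] and the mechanised proof of Dudenhefner [2]). The way Loader and Dudenhefner constrain the shape of solutions fails in the presence of η, as explained in [2, §2].
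- Stirling [14] published a proof that matching modulo βη is decidable at all orders, for one base type. The case of several base types is Problem 21 of the TLCA list [17].

### New results

**Theorem 1.** Let $K\subseteq\mathbb N$ be recursively enumerable. There are types $A$ and $A'$, with $A$ of order 7, a closed term $\Phi:A\to A'$, and a computable sequence of closed terms $Z_n:A'$, all without constants, such that
$$n\in K\iff \Phi X=Z_n\ \text{ for some closed }X:A .$$
The equivalence remains true if $X$ may contain free variables and constants.

Thus a simply typed term can have a non-recursive range.

**Corollary 2.**

1. Higher-order matching modulo βη is $\Sigma^0_1$-complete, with one base type or with several. No computable function of the instance bounds the size of a smallest solution.
2. The free cartesian closed category on one object has a morphism $\Phi:A\to A'$ for which it is undecidable whether a given morphism $1\to A'$ factors through $\Phi$.
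3. There is a terminating higher-order rewrite system in the sense of [6], with one sort, two operations and one rule, for which reducibility and one-step rewriting are undecidable. In the free cartesian closed 2-category that it generates, the existence of a 2-cell between two given morphisms is undecidable.

**Conflict with the literature.** Theorem 1 contradicts the main theorem of [14]. The problem defined in [14, §2] is the one considered here: one base type, βη-equality and a closed right-hand side. By Corollary 2(1), the small model property on which that paper rests cannot hold. I have not located the faulty step in its proof. The proof of Theorem 1 below is self-contained, apart from the existence and uniqueness of normal forms and the definition of a Turing machine. It does not settle orders 5 and 6.

### Idea of the proof

We give the unknown $X$ some operations on Church-encoded words, called *gates*. The intended solutions compose these gates into a *chain*, which describes a run of a Turing machine. As in [10, 2], some equations force the shape of a solution and others check the run. The encoding of the tape by bound variables is adapted from Urzyczyn [15] and its refinements [3, 2].

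The difficulty is to force the shape modulo η. A solution might apply its arguments to probes of its own, find out which equation it is in, and write down the right-hand side of that equation. Two devices prevent this.

First, probing a word reveals only the order in which its letters first occur. We construct gates that all agree on this information, even on ill-behaved inputs, and that differ only in how letters are repeated (Sections 2–4).

Second, we require one term to produce, from two different sets of arguments, a word without repetitions and a word in which any two distinct letters occur next to each other. This can be done only by passing all the letters, separately and in order, to a single gate or to the initial word. Repeating the argument extracts a chain (Section 5).

The numbers of occurrences of the letters are then free to carry the computation (Section 6).

## 2. Words as terms

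"Normal" means β-normal and η-long. Bound variables are chosen fresh, and substitution avoids capture. Fix integers $k\ge3$ and $m\ge1$, and write $[k]=\{1,\dots,k\}$. We write $B^r\to C$ for $B\to\dots\to B\to C$ with $r$ arguments. Put
$$L=o\to o,\qquad W=L^k\to o\to o,\qquad U=W\to W,\qquad G=(U^m\to W)\to W .$$
These types have orders 2, 3, 4 and 6. Let $I=\lambda y.y:L$.

Variables of type $L$ are called *letters*, and variables of type $o$ are called *ends*. One end, written $\bot$, is reserved; it is not bound before Section 7. For a word $u=g_1\cdots g_r$ of letters and a term $R:o$, write
$$u\cdot R=g_1(\cdots(g_r\,R)\cdots).$$

A term is *plain* if all its free variables are letters or ends. Plain terms of types $o$, $L$ and $W$ have normal forms
$$u\cdot e,\qquad \lambda y.\,u\cdot e,\qquad \lambda\bar f z.\,u\cdot e$$
respectively. Here $e$ is an end, $u$ is a word of letters, and $\bar f=f_1,\dots,f_k$.

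For $s=i_1\cdots i_r\in[k]^*$, put $f_s=f_{i_1}\cdots f_{i_r}$ and
$$\langle s\rangle=\lambda\bar fz.\,f_s\cdot z:W .$$

### First occurrences

Let $\operatorname{red}(u)$ be the word obtained from $u$ by keeping only the first occurrence of each letter. (This is the usual normal form in the free left regular band.) Define
$$u\cdot e\sim u'\cdot e'\iff \operatorname{red}(u)=\operatorname{red}(u')\text{ and }e=e'.$$
Extend $\sim$ to plain terms of types $o$, $L$ and $W$ by comparing the bodies of their normal forms, using the same bound variables.

**Lemma 3.** Let $t\sim t'$ be plain of type $W$, let $R_i\sim R_i'$ be plain of type $L$ for $i\in[k]$, and let $R_0\sim R_0'$ be plain of type $o$. Then
$$t\,R_1\cdots R_k\,R_0\sim t'\,R_1'\cdots R_k'\,R_0' .$$

*Proof.* Write $t=\lambda\bar fz.\,u\cdot e$, $R_i=\lambda y.\,u_i\cdot e_i$ and $R_0=u_0\cdot e_0$. The normal form of the application is computed by reading $u$ from left to right.

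- A letter outside $\bar f$ is copied.
- At $f_i$ we write $u_i$, and if $e_i\ne y$ we stop with end $e_i$.
- If we never stop, we finish with $u_0\cdot e_0$ when $e=z$, and with $e$ otherwise.

The equivalence $\sim$ is generated by deleting an occurrence of a letter that is not its first occurrence. So it suffices to consider one such deletion.

Suppose the occurrence is in $u$. If the reading does not reach it, the result is unchanged. If the reading reaches it, then the earlier occurrence of the same letter did not stop the reading. Hence this occurrence does not stop it either, and writes only letters already written.

If the occurrence is in some $u_i$, every copy of it in the result is a non-first occurrence. In all cases the class of the result is unchanged. ∎

Let $\iota=12\cdots k$. A word $s\in[k]^*$ is *good* if $\operatorname{red}(s)=\iota$.

Let $t=\lambda\bar fz.\,u\cdot e$ be plain. Let $\operatorname{in}(t)\in[k]^*$ list the indices of the occurrences of $f_1,\dots,f_k$ in $u$. Let $\operatorname{out}(t)$ be the word obtained by deleting those occurrences from $u$. We call $t$

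- *escaping* if $e\ne z$;
- *bad* if $e=z$ and $\operatorname{in}(t)$ is not good;
- *proper* if $e=z$ and $\operatorname{in}(t)$ is good.

A proper term with $\operatorname{out}(t)$ empty is *clean*. The clean terms are the $\langle s\rangle$ with $s$ good, and they form one $\sim$-class. Which of the three cases holds, and which letters occur in $\operatorname{out}(t)$, depend only on the $\sim$-class of $t$.

For clean $t=\langle s\rangle$ and $q\in[k]$, let $\#_q(t)\geq 1$ be the number of occurrences of $q$ in $s$. For any $t:W$ put
$$\pi_q(t)=\lambda f.\;t\,I\cdots I\,f\,I\cdots I\;:\;L\to L,$$
with $f$ in position $q$. If $t$ is clean, $\pi_q(t)$ is the Church numeral for $\#_q(t)$. We write $\mathbf 1$ and $\mathbf 2$ for the numerals one and two. Composition $\circ$ of numerals is multiplication.

### A test for properness

For $t:W$ and $R:o$, define
$$P_i(t,R)=t\;\underbrace{I\cdots I}_{i-1}\;(\lambda y.R)\;\underbrace{(\lambda y.\bot)\cdots(\lambda y.\bot)}_{k-i}\;\bot ,$$
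$$T(t,R)=t\,\bar I\,\Big(t\,\bar I\;P_1\big(t,P_2(t,\dots P_k(t,R)\dots)\big)\Big).$$
Here $y$ is fresh and $\bar I$ consists of $k$ copies of $I$. By Lemma 3, $T$ preserves $\sim$ in both arguments.

**Lemma 4.** Let $t=\lambda\bar fz.\,u\cdot e$ be plain.

1. If $t$ is escaping, then $T(t,R)=\operatorname{out}(t)\cdot e$.
2. If $t$ is bad, then $T(t,R)=u'\cdot\bot$.
3. If $t$ is proper, then $T(t,R)=\operatorname{out}(t)\operatorname{out}(t)\,u'\cdot R$.

In (2) and (3), the word $u'$ is independent of $R$ and contains only letters of $\operatorname{out}(t)$. In particular, $T(t,R)=R$ if $t$ is clean.

*Proof.* The term $t\,\bar I\,R$ equals $\operatorname{out}(t)\cdot e$ if $e\neq z$, and $\operatorname{out}(t)\cdot R$ if $e=z$. This proves (1).

Suppose $e=z$. Say that condition $i$ holds if $\operatorname{in}(t)$ has an entry $\ge i$ and the first such entry is $i$. Then $P_i(t,R)$ equals $u_i\cdot R$ if condition $i$ holds, and $u_i\cdot\bot$ otherwise. Here $u_i$ is a prefix of $\operatorname{out}(t)$ that does not depend on $R$. All $k$ conditions hold exactly when $\operatorname{in}(t)$ is good. This proves (2) and (3). ∎

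## 3. Gates

We define gates of arity $r$, first for $r=0$ and then for $r=m$. They have type $(U^r\to W)\to W$, which is $U$ for $r=0$ and $G$ for $r=m$. Let
$$J=\lambda F\,\bar fz.\;T(F,\;F\,\bar f\,z):U .$$
Write $\bar J$ for $r$ copies of $J$, and let $\bar D,\bar D_1,\dots$ range over $r$-tuples of gates of arity 0. For $r=0$ all these tuples are empty.

A *gate of arity $r$* is a term
$$H=\lambda F\,\bar fz.\;T(F\bar J,\;B\,\bar f\,z),$$
whose *body* $B:W$ has one of the following three forms.

- **Copy:** $B=F\bar J$.
- **Mark:** $B=\lambda\bar fz.\;F\bar J\,\bar f\,(f_3(f_1z))$.
- **Table:** $B=\lambda\bar fz.\;E_1f_1(E_2f_2(\cdots(E_kf_k\,z)\cdots))$. Each *entry* $E_q$ is either $\mathbf 2$ or a nonempty composition
$$\pi_{q_1}(F\bar D_1)\circ\dots\circ\pi_{q_l}(F\bar D_l).$$

Thus $J$ is the copy gate of arity 0. The only free variable of a gate is $\bot$.

**Lemma 5.** Let $H$ be a gate of arity $r$ with body $B$, and let $F:U^r\to W$ be plain.

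1. If $F\bar D\sim F\bar J$ for all $\bar D$, then
$$HF\sim\lambda\bar fz.\;T(F\bar J,\;f_\iota\cdot z).$$
2. If all the terms $F\bar D$ are clean, then $HF=B$, and this term is clean. Writing $F\bar J=\langle s\rangle$, a copy gate returns $\langle s\rangle$ and a mark gate returns $\langle s31\rangle$. For a table gate, $\#_q(HF)$ is 2 or $\prod_i\#_{q_i}(F\bar D_i)$, according to the entry $E_q$.

*Proof.* (1) If $F\bar J$ is escaping or bad, then $T(F\bar J,R)$ is independent of $R$, and the two sides are equal.

Otherwise all the $F\bar D$ are proper, and the words $\operatorname{out}(F\bar D)$ have the same set $O$ of letters. We claim that $B$ is proper and that the letters of $\operatorname{out}(B)$ lie in $O$.

This is clear for copy and mark gates. For a table gate, consider terms $\lambda fy.\,u\cdot y$ in which $u$ contains $f$ and all other letters of $u$ lie in $O$. These include $\mathbf 2$ and every $\pi_q(F\bar D)$, and they are closed under composition. So every entry has this form, and the claim follows.

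By Lemma 4(3), $T(F\bar J,R)$ writes every letter of $O$ before it reaches $R$. Hence replacing $R=B\bar fz$ by $f_\iota\cdot z$ changes neither the order of first occurrences nor the end.

(2) By Lemma 4, $T(F\bar J,R)=R$. The rest follows from the definition of $B$. ∎

Part (1) says that the class of $HF$ does not depend on the gate. In part (2), each number $\#_q(HF)$ is a nondecreasing function of the numbers $\#_{q'}(F\bar D)$.

## 4. Programs cannot distinguish gates

Variables of type $U$ or $G$ are called *gate variables*, of arity 0 or $m$ respectively. Reserve a variable $c:W$ and a gate variable $j:U$. The variable $j$ is never bound.

A *valuation* $\theta$ assigns a clean term to $c$ and a gate of the correct arity to every gate variable, subject to $\theta(j)=J$. We write $M\theta$ for the normal form of the result of this substitution in $M$. Letters and ends are left unchanged.

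A *program* is a normal term of type $o$ or $W$ whose free variables are letters, ends, gate variables or $c$. Programs of type $W$ have the form $\lambda\bar fz.M$, where $M$ is a program of type $o$. By inspection of the head variable, a program of type $o$ has one of the forms
$$e,\qquad g\,M_0,\qquad S\,(\lambda y.M_1)\cdots(\lambda y.M_k)\,M_0 . \tag{1}$$
Here $e$ is an end, $g$ is a letter, the $M_i$ are programs of type $o$, and $S$ is a *call*:
$$S=c\qquad\text{or}\qquad S=x\,(\lambda\bar p.\,t).$$
In the second form, $x$ is a gate variable of some arity $r$, $\bar p$ is a list of $r$ variables of type $U$, and $t$ is a program of type $W$.

There is no further restriction on programs. In particular, $t$ may contain letters and ends that are bound further out.

**Lemma 6.** For every program or call $M$ and all valuations $\theta,\theta'$, we have $M\theta\sim M\theta'$.

*Proof.* Use induction on $M$, for all valuations simultaneously. The cases of an end, a letter application and an abstraction are immediate. The third form in (1) follows from Lemma 3. The case $M=c$ holds because all clean terms are equivalent.

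Let $M=x(\lambda\bar p.t)$ and put $F=(\lambda\bar p.t)\theta$. Then $F\bar D=t\,\theta[\bar p:=\bar D]$. By induction these terms are all equivalent, so Lemma 5(1) gives
$$M\theta\sim\lambda\bar fz.\;T\big(t\,\theta[\bar p:=\bar J],\;f_\iota\cdot z\big).$$
By induction again, and because $T$ preserves $\sim$, the class of the right-hand side is independent of $\theta$. ∎

## 5. Two equations force a chain

Call a good word $w\in[k]^*$ *rigid* if

- **(R1)** it begins and ends with 1;
- **(R2)** it has no factor $ii$;
- **(R3)** it has the factor $ii'$ for all $i\ne i'$ in $[k]$.

A factor is a block of consecutive entries. The next lemma is the main step of the proof.

**Lemma 7.** Let $\alpha,\beta$ be valuations, $w$ a rigid word, $f_1,\dots,f_k$ distinct letters, and $e\ne\bot$ an end. Let $M$ be a program of type $o$ such that
$$M\alpha=f_\iota\cdot e,\qquad M\beta=f_w\cdot e .$$
Then there is a call $S$, smaller than $M$, with the following properties.

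1. $S\alpha=\langle\iota\rangle$ and $S\beta=\langle w\rangle$.
2. For every valuation $\theta$, the term $S\theta$ is clean, and for every $q$ the number $\#_q(S\theta)$ is at most the number of occurrences of $f_q$ in $M\theta$.
3. Every free gate variable of $S$ is free in $M$ or is $j$.

*Proof.* We use induction on the size of $M$, for all $e\neq\bot$.

Clearly $M$ is not an end. If $M=g\,M_0$, then $g=f_1$, and $f_1$ does not occur in $M_0\alpha$. By Lemma 6 it does not occur in $M_0\beta$, which contradicts (R1). Hence
$$M=S\,(\lambda y.M_1)\cdots(\lambda y.M_k)\,M_0$$
for some call $S$.

**Step 1: we may assume that $S\theta$ is clean for all $\theta$.**

This holds if $S=c$. Otherwise write $S=x(\lambda\bar p.t)$ with $t=\lambda\bar f'z'.N$, and put $t_\theta=t\,\theta[\bar p:=\bar J]$. By Lemma 6, the terms $t_\theta$ are all bad, all escaping or all proper.

If they are bad, then Lemma 4(2) shows that $M\alpha$ has end $\bot$. This is excluded.

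Suppose they are escaping, with common end $e'$. By Lemma 4(1),
$$M\theta=\operatorname{out}(t_\theta)\cdot e'\qquad\text{for all }\theta .$$
Obtain $M'$ from $N$ by renaming all the variables $\bar p$ to $j$ and erasing the letters $\bar f'$, that is, replacing each subterm $f_i'N'$ by $N'$. Then $M'$ is a program smaller than $M$, and
$$M'\theta=\operatorname{out}(t_\theta)\cdot e'=M\theta\qquad\text{for all }\theta .$$
The induction hypothesis for $M'$ proves the lemma in this case.

Suppose they are proper. By Lemma 4(3), the word of $M\alpha$ begins with $\operatorname{out}(t_\alpha)\operatorname{out}(t_\alpha)$. It has no repeated letter, so $t_\alpha$ is clean. By Lemma 6, $t$ is clean under every valuation. By Lemma 5(2), so is $S$.

**Step 2: decomposition into blocks.**

Write $S\theta=\langle s_\theta\rangle$ with $s_\theta$ good, and write
$$M_i\theta=u_{i,\theta}\cdot e_i\qquad(0\le i\le k).$$
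By Lemma 6, neither the end $e_i$ nor the set $A_i$ of letters of $u_{i,\theta}$ depends on $\theta$. Define $h$, $l$ and $s'_\theta$ as follows.

- If $e_i=y$ for all $i\in[k]$, put $h=0$, $l=k$ and $s'_\theta=s_\theta$.
- Otherwise, let $h\in[k]$ be least with $e_h\neq y$. Put $l=h-1$, and let $s'_\theta$ be the prefix of $s_\theta$ before its first $h$.

Since $s_\theta$ is good, $\operatorname{red}(s'_\theta)=1\cdots l$ in both cases. Let $V_\theta$ be obtained from $s'_\theta$ by replacing each $i$ with the block $u_{i,\theta}$. Then
$$M\theta=V_\theta\,u_{h,\theta}\cdot e_h .$$
Taking $\theta=\alpha$, we see that the sets $A_1,\dots,A_l,A_h$ are pairwise disjoint and have union $\{f_1,\dots,f_k\}$.

**Step 3: three cases.**

*Case (a): $A_h\neq\emptyset$.* The word $f_w$ ends with $f_1$, so $f_1\in A_h$. By disjointness, $f_1$ does not occur in $V_\beta$. But $f_w$ also begins with $f_1$, so $V_\beta$ is empty. Hence $A_1,\dots,A_l$ are all empty, and $M\theta=M_h\theta$ for every $\theta$. Apply the induction hypothesis to $M_h$.

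*Case (b): $A_h=\emptyset$, and exactly one $A_i$ with $1\le i\le l$ is nonempty.* Then
$$M\theta=(u_{i,\theta})^{n_\theta}\cdot e\qquad\text{with }n_\theta\ge1 .$$
We have $n_\alpha=1$, because $f_\iota$ has no repeated letter. By (R1), the word $u_{i,\beta}$ begins and ends with $f_1$, so (R2) gives $n_\beta=1$. Therefore
$$M_i\alpha=f_\iota\cdot y,\qquad M_i\beta=f_w\cdot y .$$
For every $\theta$, each letter occurs in $M_i\theta$ at most as often as in $M\theta$. Apply the induction hypothesis to $M_i$, with the end $y$.

*Case (c): $A_h=\emptyset$, and at least two of $A_1,\dots,A_l$ are nonempty.* Take a nonempty $A_i$, and choose a letter $g\in\{f_1,\dots,f_k\}\setminus A_i$. For every $g'\in A_i$, the word $V_\beta=f_w$ has the factor $gg'$, by (R3). That occurrence of $g'$ lies in a block $u_{i,\beta}$, and the preceding $g$ does not. So $g'$ is the first letter of $u_{i,\beta}$. Since this holds for every $g'\in A_i$, the set $A_i$ is a singleton.

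The sets $A_1,\dots,A_l$ cover $k$ letters. Hence $l=k$, all of them are singletons, and $s'_\theta=s_\theta$. Comparing first occurrences in $V_\alpha=f_\iota$ gives $A_i=\{f_i\}$. So each $u_{i,\theta}$ is a positive power of $f_i$.

Neither $\iota$ nor $w$ has a factor $ii$. Thus $u_{i,\alpha}=u_{i,\beta}=f_i$, which gives $s_\alpha=\iota$ and $s_\beta=w$. Finally, $f_q$ occurs in $M\theta$ exactly $\#_q(S\theta)\cdot|u_{q,\theta}|$ times, and $|u_{q,\theta}|\geq1$. The call $S$ therefore has all the required properties. ∎

We now choose the words and the two valuations. Put
$$v=12\cdots k\,1\;\Big(\prod_{\substack{2\le i,i'\le k\\ i\ne i'}} i\,i'\,1\Big)\;2\,1,\qquad w_n=v\,(31)^n ,$$
where the product is concatenation in any fixed order. Since $k\ge3$, every $w_n$ is rigid. Note that $v$ does not end with $31$.

Fix two variables $x_a,x_b:G$, and define valuations $\alpha$ and $\beta$ as follows.

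- $\alpha(c)=\langle\iota\rangle$, and $\alpha$ assigns a copy gate to every gate variable.
- $\beta(c)=\langle v\rangle$, $\beta(x_a)$ is the mark gate, and $\beta$ assigns a copy gate to every other gate variable.

*Chains* are the terms of type $W$ generated by
$$C::=c\ \mid\ p\,C\ \mid\ x\,(\lambda p_1\dots p_m.\,C),$$
where $p,p_1,\dots,p_m:U$ and $x:G$ are variables other than $j$. By Lemma 5(2), $C\theta$ is clean for every chain $C$ and every valuation $\theta$.

**Proposition 8.**

1. If a chain $C$ has exactly $n$ occurrences of $x_a$, then $C\alpha=\langle\iota\rangle$ and $C\beta=\langle w_n\rangle$.
2. Let $t$ be a program of type $W$ with $t\alpha=\langle\iota\rangle$ and $t\beta=\langle w_n\rangle$. Then every $t\theta$ is clean. Moreover, there is a chain $C$ with exactly $n$ occurrences of $x_a$, whose free gate variables are free in $t$, such that
$$\#_q(C\theta)\le\#_q(t\theta)\qquad\text{for all }q\text{ and }\theta .$$

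*Proof.* Part (1) follows from Lemma 5(2) by induction on $C$.

In part (2), cleanness follows from Lemma 6. We construct $C$ by induction on the size of $t=\lambda\bar fz.M$. Apply Lemma 7 to $M$ to obtain a call $S$. It suffices to find a suitable chain with $\#_q(C\theta)\le\#_q(S\theta)$ for all $q$ and $\theta$.

If $S=c$, then $v=w_n$, so $n=0$. Take $C=c$.

Otherwise $S=x(\lambda\bar p.t')$, with $t'$ smaller than $t$. Both $\alpha$ and $\beta$ already send $\bar p$ to $\bar J$. Since $S\alpha$ is clean, Lemma 4 shows that $t'\alpha$ is clean. By Lemma 6, every $t'\theta$ is clean, so Lemma 5(2) applies. It gives $t'\alpha=\langle\iota\rangle$, and it determines $t'\beta$:

- If $x\ne x_a$, then $t'\beta=\langle w_n\rangle$.
- If $x=x_a$, then $t'\beta=\langle s\rangle$ with $s31=w_n$. Hence $n\ge1$ and $s=w_{n-1}$.

Let $C'$ be the chain that the induction hypothesis provides for $t'$. If $x=j$, then $S\theta=t'\theta$ for all $\theta$, and we take $C=C'$. Otherwise take $C=x(\lambda\bar p.C')$. The inequalities for $C'$ hold at every valuation $\theta[\bar p:=\bar D]$. The formulas of Lemma 5(2) are nondecreasing, so $\#_q(C\theta)\le\#_q(S\theta)$. ∎

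## 6. Chains simulate Turing machines

We use the standard presentation of a Turing machine by length-preserving rules, as in [15, 3].

**Lemma 9.** Let $K\subseteq\mathbb N$ be recursively enumerable. There are a finite alphabet $\Sigma$, containing distinct symbols $\triangleright,a,b,\checkmark$, and rules
$$\sigma_l\tau_l\to\sigma'_l\tau'_l\qquad(l\in[m],\ m\geq 1)$$
between words of length two, such that $n\in K$ if and only if
$$\triangleright\,a^nb^d\to^*\checkmark^{\,1+n+d}\qquad\text{for some }d\ge0 .$$

*Proof.* Take a Turing machine with a one-way infinite tape, a left end marker and blank symbol $b$, which moves its head at every step. Choose it so that, started on the marker with input $a^n$, it reaches the state $\mathsf{halt}$ exactly when $n\in K$.

Let $\Sigma$ consist of the tape symbols, the pairs (state, tape symbol), and $\checkmark$. Let $\triangleright$ be the pair (initial state, marker). A transition that reads $\sigma$ in state $s$, writes $\sigma'$ and enters state $s'$ gives the rules
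$$(s,\sigma)\,\tau\to\sigma'\,(s',\tau)\qquad\text{or}\qquad\tau\,(s,\sigma)\to(s',\tau)\,\sigma'$$
for all tape symbols $\tau$, according as it moves right or left. For all tape symbols $\sigma,\tau$, add
$$(\mathsf{halt},\sigma)\,\tau\to\checkmark\checkmark,\qquad\checkmark\tau\to\checkmark\checkmark,\qquad\tau\checkmark\to\checkmark\checkmark .$$

Until $\checkmark$ first appears, a derivation follows a run of the machine, and $\checkmark$ can first appear only in the state $\mathsf{halt}$. Conversely, if the machine halts, choose $d$ so large that the head never reaches the last cell. Simulate the run, then apply the added rules. ∎

Fix this system, and let $m$ be its number of rules. Let
$$Q=\Sigma\ \sqcup\ \{\sigma^\bullet:\sigma\in\Sigma\}\ \sqcup\ \{\dashv_a,\dashv_b\}.$$
Put $k=|Q|$ and identify $Q$ with $[k]$ in any way. The dot will mark the last cell of the tape. The symbols $\dashv_a$ and $\dashv_b$ will mark the place where the tape can grow.

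For $\sigma,\sigma'\in\Sigma$, let $D[\sigma,\sigma']$ be the table gate of arity 0 with entries
$$E_\sigma=\pi_{\sigma'}(F),\qquad E_{\sigma^\bullet}=\pi_{\sigma'^{\bullet}}(F),\qquad E_q=\mathbf 2\ \text{ for all other }q .$$
The left and right halves of the rules give two $m$-tuples of gates,
$$\bar D_{\rm left}=\big(D[\sigma_l,\sigma'_l]\big)_{l\in[m]},\qquad \bar D_{\rm right}=\big(D[\tau_l,\tau'_l]\big)_{l\in[m]} .$$

Define a third valuation $\gamma$. Let $\gamma(c)=\langle1^{\varepsilon_1}\cdots k^{\varepsilon_k}\rangle$, where $\varepsilon_q=1$ for $q\in\{\checkmark,\checkmark^\bullet,\dashv_a,\dashv_b\}$ and $\varepsilon_q=2$ otherwise. For $\xi\in\{a,b\}$, let $\gamma(x_\xi)$ be the table gate of arity $m$ with entries
$$E_\sigma=\pi_\sigma(F\bar J),\qquad E_{\sigma^\bullet}=\pi_\sigma(F\bar D_{\rm left})\qquad(\sigma\in\Sigma),$$
and, for $\zeta\in\{a,b\}$,
$$E_{\dashv_\zeta}=\begin{cases}\mathbf 2&\text{if }(\zeta,\xi)=(b,a),\\[2pt] \pi_{\xi^\bullet}(F\bar D_{\rm right})\circ\pi_{\dashv_\xi}(F\bar J)&\text{otherwise.}\end{cases}$$
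All other gate variables receive copy gates.

**Proposition 10.** We have $n\in K$ if and only if there is a chain $C$, with free variables among $x_a,x_b,c$ and exactly $n$ occurrences of $x_a$, such that
$$\#_{\triangleright^\bullet}(C\gamma)=\#_{\dashv_a}(C\gamma)=1 . \tag{2}$$

*Proof.* Name the lists of variables bound along a chain $\bar p^{\,1},\bar p^{\,2},\dots$, from the outside inwards. For $d\geq0$ and $0\le i\le d+1$, let $\theta^d_i$ be the valuation that agrees with $\gamma$ except that, for $1\le h\le d$,
$$\theta^d_i(\bar p^{\,h})=\begin{cases}\bar D_{\rm left}&\text{if }i=h-1,\\ \bar D_{\rm right}&\text{if }i=h,\\ \bar J&\text{otherwise.}\end{cases}$$

Let $C$ be a chain with free variables among $x_a,x_b,c,\bar p^{\,1},\dots,\bar p^{\,d}$. Let $u=u_0\cdots u_d\in\Sigma^{d+1}$ and $\zeta\in\{a,b\}$. Say that $C$ *accepts* $(u,\zeta)$ if all of the following numbers equal 1:
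$$\#_{u_i}(C\theta^d_i)\quad(0\le i<d),\qquad \#_{u_d^\bullet}(C\theta^d_d),\qquad \#_{\dashv_\zeta}(C\theta^d_{d+1}).$$
Lemma 5(2) gives a rule for each form of chain.

**Stop.** The chain $c$ accepts $(u,\zeta)$ exactly when $u=\checkmark^{d+1}$.

**Rewrite.** The chain $p^h_l\,C'$ accepts $(u,\zeta)$ exactly when $u_{h-1}u_h=\sigma_l\tau_l$ and $C'$ accepts $(u',\zeta)$, where $u'$ results from applying rule $l$ to those two cells. Indeed, $p^h_l$ denotes $D[\sigma_l,\sigma'_l]$ at $i=h-1$, denotes $D[\tau_l,\tau'_l]$ at $i=h$, and denotes $J$ at every other $i$.

**Append.** The chain $x_\xi(\lambda\bar p^{\,d+1}.C')$ accepts $(u,\zeta)$ exactly when $(\zeta,\xi)\ne(b,a)$ and $C'$ accepts $(u\xi,\xi)$. Indeed, if $(\zeta,\xi)=(b,a)$, the last of the numbers is 2. Otherwise the numbers are
$$\#_{u_i}(C'\theta^{d+1}_i)\quad(0\le i<d),\qquad \#_{u_d}(C'\theta^{d+1}_d),\qquad \#_{\xi^\bullet}(C'\theta^{d+1}_{d+1})\cdot\#_{\dashv_\xi}(C'\theta^{d+1}_{d+2}),$$
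and a product of positive integers is 1 exactly when both factors are 1.

Condition (2) says that $C$ accepts $(\triangleright,a)$. Read $C$ from the outside inwards as a list of instructions, starting from the word $\triangleright$. By the three rules, (2) holds exactly when every rewrite instruction is applicable, no $a$ is appended after a $b$, and the final word consists only of the symbol $\checkmark$.

Suppose such a chain has $n$ occurrences of $x_a$. The symbols it appends form a word $a^nb^d$. A rewrite step remains valid when symbols are added on the right, so we may perform all the appends first. This gives $\triangleright a^nb^d\to^*\checkmark^{1+n+d}$, and hence $n\in K$.

Conversely, given such a derivation, take the chain that appends $a^nb^d$, performs the steps of the derivation, and stops. ∎

## 7. Proofs of the main results

Let
$$A=G\to G\to W\to W,$$
a type of order 7. For $X:A$ and a valuation $\theta$, write
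$$X[\theta]=X\;\theta(x_a)\;\theta(x_b)\;\theta(c).$$
Consider the four equations
$$X[\alpha]=\langle\iota\rangle,\qquad X[\beta]=\langle w_n\rangle,\qquad \pi_{\triangleright^\bullet}(X[\gamma])=\mathbf 1,\qquad \pi_{\dashv_a}(X[\gamma])=\mathbf 1 . \tag{$*_n$}$$

**Proposition 11.** If $n\in K$, then $(*_n)$ has a closed solution without constants. If $(*_n)$ has any solution, possibly containing constants and free variables (including $\bot$), then $n\in K$.

*Proof.* Let $n\in K$, and take the chain $C$ of Proposition 10. Then $X=\lambda x_ax_bc.\,C$ is closed. It satisfies the first two equations by Proposition 8(1), and the last two by (2).

Conversely, let $X$ be a solution. Replace each constant of $X$, and each free variable of $X$ other than $\bot$, by the term $\lambda\bar y.\bot$ of the same type. These symbols occur nowhere else in $(*_n)$, so the result is still a solution. Its normal form is $\lambda x_ax_bc.\,t$, where $t$ is a program whose free gate variables are among $x_a,x_b$. Moreover, $X[\theta]=t\theta$ for every valuation $\theta$.

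By the first two equations, Proposition 8(2) applies to $t$. It gives a chain $C$ with free variables among $x_a,x_b,c$ and exactly $n$ occurrences of $x_a$. By the last two equations, for $q\in\{\triangleright^\bullet,\dashv_a\}$ we have
$$1\le\#_q(C\gamma)\le\#_q(t\gamma)=1 .$$
Proposition 10 now gives $n\in K$. ∎

**Proof of Theorem 1.** Let $\kappa$ be a variable of type $W\to W\to(L\to L)\to(L\to L)\to o$. Put
$$\ell(X)=\kappa\;X[\alpha]\;X[\beta]\;\pi_{\triangleright^\bullet}(X[\gamma])\;\pi_{\dashv_a}(X[\gamma]),\qquad N_n=\kappa\;\langle\iota\rangle\;\langle w_n\rangle\;\mathbf 1\;\mathbf 1 ,$$
and define
$$\Phi=\lambda X\,\bot\,\kappa.\;\ell(X),\qquad Z_n=\lambda\bot\,\kappa.\;N_n .$$
These terms are closed and contain no constants, and $\Phi$ does not depend on $n$. Given $X$, choose the bound variables $\bot$ and $\kappa$ fresh for it. By uniqueness of normal forms, $\Phi X=Z_n$ is then equivalent to $(*_n)$. Apply Proposition 11. ∎

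**Proof of Corollary 2.** Take $K$ to be $\Sigma^0_1$-complete.

(1) Solvability is recursively enumerable, since βη-equality is decidable. Theorem 1 gives hardness. Additional base types do not create solutions of our instances, because one can map all base types to $o$. A computable bound on smallest solutions would give a decision procedure by exhaustive search.

For (2) and (3) we use two standard facts. Morphisms of a free cartesian closed category are terms of the λ-calculus with products and unit, modulo βη [5]. Terms of that calculus have unique long normal forms [4], and such a form contains no pair, projection or unit if its type and the types of its free symbols involve only $\to$. So products and unit add neither terms nor equations at the types used here.

(2) The morphism $Z_n:1\to A'$ factors through $\Phi$ exactly when $\Phi X=Z_n$ has a closed solution, that is, when $n\in K$.

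(3) Regard $\bot$ and $\kappa$ as the operations of a signature with the single sort $o$. Take the single rule
$$X:A\ \vdash\ \ell(X)\longrightarrow\bot\ :\ o .$$
A rewrite step replaces a subterm headed by $\kappa$ in a normal term by $\bot$. This decreases the size, so the system terminates.

The only occurrence of $\kappa$ in $N_n$ is at the root. Hence $N_n$ is reducible exactly when it is an instance of $\ell(X)$, and in that case it rewrites to $\bot$ in one step. By Proposition 11, this happens exactly when $n\in K$.

The rule satisfies the three conditions of [6, §4.1]: its left-hand side is not a variable, its type is a sort, and its variable occurs free on the left. For such systems, the soundness and completeness theorem of that section says that the free cartesian closed 2-category has a 2-cell $M\Rightarrow M'$ exactly when $M$ rewrites to $M'$ in finitely many steps. So there is a 2-cell $N_n\Rightarrow\bot$ exactly when $n\in K$. ∎
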